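\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\title{Higher double ramification cycles and Feynman periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\oM}{\overline{M}\vphantom{M}}
\newcommand{\oJ}{\overline{J}}
\newcommand{\DR}{\mathbf{DR}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\br}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Aut}{Aut}

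\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{corollary}{proposition}
\numberwithin{proposition}{section}

\begin{document}

\begin{abstract}
The double ramification cycle is a polynomial in the ramification orders. We show that its higher rank analogues, which govern logarithmic stable maps to toric varieties, are polynomial to leading order, and we compute the leading term on the whole moduli space of stable curves. Its coefficients need not be rational: $\zeta(3)$ occurs in rank two and genus three, and over all ranks and genera they span exactly the algebra of Feynman periods.
\end{abstract}

\maketitle

\section{Introduction}

Let $\oM = \oM_{g,n}$ be the stack of complex stable curves, with $g, n \geq 1$, and call a vector $\ba \in \Z^n$ of sum zero a \emph{weighting}. Over the locus of smooth curves, a weighting determines the Abel section $\sigma_\ba = \cO(\sum a_i p_i)$ of the universal Jacobian. Resolving $\sigma_\ba$ and pulling back the zero section produces the logarithmic double ramification cycle, a class of codimension $g$ on a blowup of $\oM$ \cite{Ho,MW2}. Given $r$ weightings, we multiply these classes and push forward to obtain the \emph{double ramification cycle of rank $r$},
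\begin{equation*}
\DR_g(\ba_1, \ldots, \ba_r) \in H^{2rg}(\oM, \Q)
\end{equation*}
(see \cite{HPS,HS,MR}). For $r = 1$ it is the image of the virtual class of rubber maps to a rational curve. In general it plays the same role for toric varieties of dimension $r$ \cite{Ra,RU}.

We want to know how this class depends on the weightings. On curves of compact type it is the polynomial $\prod_j \theta_{\ba_j}^g / g!$, where $\theta_\ba$ is the pullback of the theta divisor. We will show that this formula remains true to leading order on all of $\oM$, provided the product is taken in the limit over all blowups, and we will identify the real numbers that this limit produces.

For a graph with edge set $E$, put $\Psi = \sum_T \prod_{e \notin T} \ell_e$, the sum being over maximal forests. A \emph{Feynman period} is an absolutely convergent integral
\begin{equation} \label{eqn:period}
\int_{\ell_e > 0,\ \ell_o = 1} \frac{N(\ell)}{\Psi(\ell)^k} \prod_{e \neq o} d\ell_e ,
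\end{equation}
where $o \in E$, $k \in \Z$, and $N$ is a Laurent polynomial over $\Q$. Let $\sF \subset \R$ be the $\Q$-algebra generated by the Feynman periods of all graphs. We write $|\ba| = 1 + \max |a_{ji}|$.

\begin{theorem}
\begin{enumerate}[label=(\roman*)]
\item There is a polynomial $P_{g,n}^r$ with coefficients in $H^{2rg}(\oM, \R)$, homogeneous of degree $2g$ in each of $r$ weightings, such that
\begin{equation*}
\DR_g(\ba_1, \ldots, \ba_r) = P_{g,n}^r(\ba_1, \ldots, \ba_r) + O(|\ba|^{2rg-2}) .
\end{equation*}
It is the coefficient of $t_1^g \cdots t_r^g$ in the graph sum~\eqref{eqn:graphsum}.
\item For fixed $g$ and $r$, the polynomials $P_{g,n}^r$ have rational coefficients for all $n$ if and only if $r = 1$ or $g \leq 2$. There is a class $\alpha \in H^8(\oM_{3,4}, \Q)$ with
\begin{equation} \label{eqn:zeta}
\int_{\oM_{3,4}} \alpha \cdot \DR_3\bigl((k,-k,0,0), (0,0,k,-k)\bigr) = \bigl(q + q' \zeta(3)\bigr) k^{12} + O(k^{10}),
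\end{equation}
where $q, q' \in \Q$ and $q' \neq 0$.
\item As $g$, $n$, $r$, the weightings, and $\alpha \in H^\ast(\oM_{g,n}, \Q)$ vary, the numbers
\begin{equation*}
\lim_{k \to \infty} k^{-2rg} \int_{\oM_{g,n}} \alpha \cdot \DR_g(k\ba_1, \ldots, k\ba_r)
\end{equation*}
span exactly $\sF$ over $\Q$.
\end{enumerate}
\end{theorem}

Eliashberg asked for a formula for the double ramification cycle. Hain \cite{Ha} and Grushevsky--Zakharov \cite{GZ} computed the pullback of the zero section on curves of compact type, and Marcus--Wise \cite{MW1}, extending \cite{CMW}, identified it there with the class of rubber maps. Pixton's formula on all of $\oM$ was proved in \cite{JPPZ}. A basic property of that formula is that it is a polynomial in the weighting \cite{Pi,Sp}. In higher rank the cycles are tautological \cite{HS,MR}, they can be computed for any given weightings by the formula of \cite{HMPPS}, and in rank two they have a refinement that obeys a multiple cover formula \cite{BCU}. They are known not to be polynomial, and Corey--Markwig--Ranganathan \cite{CMR} raised the problem of understanding this failure.

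Part~(i) bounds the failure, and part~(ii) shows that it cannot be repaired by chambers, congruence conditions, or greatest common divisors. Indeed, the left side of~\eqref{eqn:zeta} takes rational values and $\zeta(3)$ is irrational \cite{Ap}, so it agrees with no polynomial on any infinite set of positive integers $k$. The algebra $\sF$ in part~(iii) is studied in \cite{BEK,Bro}. The wheel graphs show that it contains $\zeta(2m+1)$ for every $m \geq 1$, so it has infinite dimension over $\Q$ \cite{Ri}. In our proof of~(iii) the rank grows with the period, and we do not know whether rank two would suffice.

Several ingredients come from earlier work. Theta divisors were treated as limits over blowups in \cite{BKK} and \cite{YZ}, and our estimates for such limits follow the approach of Dang--Favre \cite{DF}. Their relation to convex bodies and Monge--Amp\`ere measures appears in \cite{BB}; see also \cite{Al}. Amini--Bloch--Burgos Gil--Fres\'an \cite{ABBF} found Feynman \emph{integrands} in the asymptotics of the height pairing. Integration over a region swept out by harmonic flows, which we use in Section~\ref{sec:K4}, occurs in holomorphic field theory \cite{BGKWY}.

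\section{Theta classes}

The blowup on which a logarithmic double ramification cycle lives depends on the weighting. We therefore need estimates that are uniform in the blowup.

\subsection{Products on birational models}

Let $S$ be a smooth projective variety of dimension $d$ with an ample class $H$. A \emph{model} is a smooth projective variety with a birational morphism to $S$. We identify a class on a model with its pullbacks to higher models, and we write $\br{\gamma} \in H^\ast(S,\R)$ for the pushforward of $\gamma$. For a numerical class $D$ of $\R$-divisors on a model, put
\begin{align*}
|D| &= \inf \{ c : cH + D \text{ and } cH - D \text{ are pseudoeffective} \}, \\
\|D\| &= \inf \{ (N + N') \cdot H^{d-1} : D = N - N' \text{ with } N, N' \text{ nef on some model} \} .
\end{align*}

\begin{lemma} \label{lem:norms}
We have $|D| = O(\|D\|)$ and $\br{D_1 \cdots D_m} = O(|D_1| \, \|D_2\| \cdots \|D_m\|)$, with constants independent of the model.
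\end{lemma}
\begin{proof}
If $N$ is nef then $cH - N$ is big for $c > d \, (N \cdot H^{d-1}) / H^d$, by Siu's inequality \cite[Theorem~2.2.15]{La}. This proves the first claim. For the second, we may assume $D_2, \ldots, D_m$ nef. If $c > |D_1|$, the two classes $\br{(cH \pm D_1) D_2 \cdots D_m}$ are limits of effective classes. The norm of an effective class is bounded by a constant times its degree, since every smooth real $(p,p)$-form is dominated by a multiple of the $p$-th power of a K\"ahler form. The two degrees add up to $2c \, H^{d-m+1} D_2 \cdots D_m$. Now use Siu's inequality to replace each $D_i$ in turn by a multiple of $H$.
\end{proof}

Call a sequence of divisor classes \emph{tame} if it is bounded for $\|\cdot\|$ and Cauchy for $|\cdot|$. We identify two tame sequences when their difference tends to zero for $|\cdot|$. By the lemma, $\br{D_1 \cdots D_m}$ extends to a multilinear function of tame sequences, and the limit defining it may be taken one factor at a time.

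\subsection{The Abel section} \label{sec:abel}

Suppose now that we have a map $S \to \oM$ such that the locus $U \subset S$ of smooth curves is nonempty. To produce classes on $\oM$ we take $S \to \oM$ surjective and generically finite, push forward, and divide by the degree; we keep the notation $\br{\gamma}$ for the result.

Let $J$ be the universal Jacobian of smooth curves, and let $\oJ \to \oM$ be its compactification for a small nondegenerate stability condition \cite{KP}. This is a smooth proper stack parameterizing certain line bundles on quasistable curves, and it contains the zero section. Write $[0]$ for the class of that section. The logarithmic double ramification cycle is $\sigma_\ba^\ast [0]$ on any model where $\sigma_\ba$ extends to a map to $\oJ$ \cite{HKP,HMPPS}.

Let $\Gamma$ be a graph with oriented edges $E$, vertices $V$, and boundary map $\partial : \R^E \to \R^V$. A \emph{flow with source $\ba$} is a solution of $\partial w = \ba$. Define the \emph{energy}
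\begin{equation*}
\phi_\ba(\ell) = \min_{\partial w = \ba} \ \frac12 \sum_e \ell_e w_e^2 \qquad (\ell \in \R_{\geq 0}^E) .
\end{equation*}
It is a quadratic form in $\ba$. For integral $\ba$, let $\phi_\ba^\Z$ be the minimum over integral flows. Both minima are attained on flows without directed cycles, which satisfy $|w_e| \leq \sum_v |a_v|$. The real minimizer is orthogonal to the cycles and lies within a bounded distance of an integral flow, so
\begin{equation} \label{eqn:round}
0 \leq \phi_\ba^\Z - \phi_\ba \leq c \sum \ell_e
\end{equation}
with $c$ independent of $\ba$.

A weighting gives a source on every stable graph. The functions $\phi_\ba^\Z$ are piecewise linear and compatible with edge contraction, so they define a $\Q$-divisor on a blowup of $\oM$. In the same way $\sum \ell_e$ defines the boundary divisor $\delta$. Put
\begin{equation*}
\Theta_\ba = \frac12 \sum a_i^2 \psi_i - \phi_\ba^\Z .
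\end{equation*}

\begin{lemma} \label{lem:theta}
There is a class $\Theta$ on a blowup of $\oJ$, centered outside $J$, such that $\sigma_\ba^\ast \Theta = \Theta_\ba$ numerically for every $\ba$. Its restriction to $J$ is the symmetric theta class, trivialized along the zero section.
\end{lemma}
\begin{proof}
Let $L$ be a universal line bundle on the quasistable curve $\pi$ over $\oJ$. Near a point of $\oJ$, consider the monomials $\prod t_e^{w_e^2}$, where the $t_e$ are the smoothing parameters of the nodes and $w$ runs over the integral flows whose source is the multidegree of $L$. The ideals they generate glue. Blow up the resulting ideal, call the divisor it defines $F$, and set $\Theta = -\frac12 (\pi_\ast c_1(L)^2 + F)$. On $J$ this is the usual expression for the theta class.

We compare degrees on a curve $B$ that meets $U$. On a regular semistable surface over $B$, the degree of $\sigma_\ba^\ast \Theta$ is $-\frac12 (L^2 + \sum_{b \in B} \min \sum_e w_e^2)$. Twist $L$ by a vertical divisor $\sum \varphi_v C_v$. If $\mathbf d$ is the multidegree of $L$, then $L^2$ increases by $2 \varphi \cdot \mathbf d - |\partial^\ast \varphi|^2$. The flows are translated by $-\partial^\ast \varphi$, so $\sum w_e^2$ decreases by the same amount. We may therefore take $L = \cO(\sum a_i p_i)$, which gives the degree of $\Theta_\ba$.
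\end{proof}

Choose a smooth projective compactification $Y \to S$ of the fiber power $J_U^r$, with simple normal crossings boundary $\bigcup Y_i$, such that each projection extends to a map to the blowup in Lemma~\ref{lem:theta}. The section $\sigma = (\sigma_{\ba_1}, \ldots, \sigma_{\ba_r})$ extends to a map from a model of $S$ to $Y$.

\begin{lemma} \label{lem:growth}
Let $\gamma \in \mathrm{CH}^m(Y)_\Q$. If $m = 1$ then $\|\sigma^\ast \gamma\| = O(|\ba|^2)$. If $\gamma$ vanishes on $J_U^r$ then $\br{\sigma^\ast \gamma} = O(|\ba|^{2m-2})$.
\end{lemma}
\begin{proof}
Let $N$ be very ample on $Y$. The number $\sigma^\ast N \cdot H^{d-1}$ is a Weil height of $\sigma$, regarded as a point of an abelian variety over $\C(S)$. It is $O(|\ba|^2)$ by the theorem of N\'eron and Tate \cite[Section~9.2]{BG}. The first claim follows.

For the second, write $\gamma$ as a sum of pushforwards of classes $\gamma_i \in \mathrm{CH}^{m-1}(Y_i)_\Q$. Represent the $\gamma_i$ and a test class $\alpha$ on $S$ by smooth forms, and dominate these by powers of K\"ahler forms. We get
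\begin{equation*}
\Bigl| \int \alpha \cdot \sigma^\ast \gamma \Bigr| \leq c \sum_i \sigma^\ast Y_i \cdot (\sigma^\ast N)^{m-1} H^{d-m} \leq c \, \delta \cdot (\sigma^\ast N)^{m-1} H^{d-m} ,
\end{equation*}
because the $Y_i$ lie over $\delta$. Lemma~\ref{lem:norms} finishes the proof.
\end{proof}

By~\eqref{eqn:round} and the last two lemmas, the sequence
\begin{equation*}
\theta_\ba = (k^{-2} \Theta_{k\ba})_{k \geq 1}
\end{equation*}
is tame and depends quadratically on $\ba$. We also write $\phi_\ba$ for the tame sequence $\frac12 \sum a_i^2 \psi_i - \theta_\ba$.

\begin{proposition} \label{prop:asymptotic}
$\DR_g(\ba_1, \ldots, \ba_r) = (g!)^{-r} \br{\theta_{\ba_1}^g \cdots \theta_{\ba_r}^g} + O(|\ba|^{2rg-2})$.
\end{proposition}
\begin{proof}
In the rational Chow ring of the abelian scheme $J_U$ we have $[0] = \Theta^g / g!$; this is a consequence of \cite{DM}, see \cite{GZ}. By Lemma~\ref{lem:growth}, the proposition holds with $\Theta_{\ba_j}$ in place of $\theta_{\ba_j}$. Uniformly in $k$ we have $|\Theta_{\ba_j} - k^{-2} \Theta_{k\ba_j}| = O(1)$ and $\|k^{-2} \Theta_{k\ba_j}\| = O(|\ba|^2)$. So Lemma~\ref{lem:norms} lets us replace the factors one at a time.
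\end{proof}

\subsection{Forgetting a point}

Let $\pi : \oM_{g,n+1} \to \oM_{g,n}$ forget the last marking. We extend weightings by zero, so that $\Theta_\ba$ is compatible with $\pi^\ast$. Put $\by = (-1, 0, \ldots, 0, 1)$.

\begin{lemma} \label{lem:lower}
Let $\ba$ be a weighting on $n$ points and $\gamma$ a monomial in theta classes of such weightings. The coefficient of $t^2$ in $\pi_\ast \br{\theta_{\ba + t\by}^m \gamma}$ is $m(g - m + 1) \br{\theta_\ba^{m-1} \gamma}$.
\end{lemma}
\begin{proof}
Write $\theta_{\ba + t\by} = \theta_\ba + t\beta + t^2 \theta_\by$. The coefficient of $t^2$ in its $m$-th power is $m \theta_\ba^{m-1} \theta_\by + \binom m2 \theta_\ba^{m-2} \beta^2$. Limits may be taken one factor at a time. It is therefore enough to show that, after pushforward to any fixed model $X$ of $S$, the classes $\theta_\by$ and $\beta^2$ become $g$ and $-2\theta_\ba$.

The first assertion holds because $\Theta_{k\by}$ has degree $gk^2$ on a smooth fiber. The second may be tested on very general complete intersection curves $B \subset X$, so we work on the minimal regular model $C \to B$ of the pulled back curve. On each singular fiber choose a potential $\varphi$ with $\partial \partial^\ast \varphi = \ba$. The function $\phi_{\ba + \by} - \phi_\ba - \phi_\by$ is the potential difference between the last marking and the first. It is linear along each edge, and it has slope $a_i$ along the $i$-th leg for $i \neq 1$ and slope zero along the first. The remaining term of $\beta$ is $-a_1 \psi_1 = -a_1 (\pi^\ast \psi_1 + p_1)$. Hence, by~\eqref{eqn:round}, the tame sequence $\beta$ on $C$ is equivalent to the divisor
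\begin{equation*}
-\sum a_i p_i - \sum \varphi_v C_v
\end{equation*}
plus a multiple of the fiber. This divisor is orthogonal to all $C_v$, so its square is $-\sum a_i^2 \, \psi_i \cdot B + \sum \varphi_v a_v = -2 \theta_\ba \cdot B$.
\end{proof}

\begin{corollary} \label{cor:lower}
Fix $g$, $r$, and a $\Q$-subspace $W \subset \R$. Suppose that $\br{\theta_{\ba_1}^g \cdots \theta_{\ba_r}^g}$ lies in $H^\ast(\oM_{g,n}, \Q) \otimes W$ for all $n$ and all weightings. Then so does $\br{\theta_{\ba_1}^{m_1} \cdots \theta_{\ba_r}^{m_r}}$ whenever $0 \leq m_j \leq g$.
\end{corollary}

\section{Convex bodies}

The pushforward of a product of energies can be computed on the \'etale charts $[\mathbf A^E / \mathbf G_m^E]$ of the Artin fan of $\oM$. On each chart it is the Laplace transform of a convex body.

\subsection{The graph sum}

Let $\sC(E)$ be the cone of concave Lipschitz functions on $\R_{\geq 0}^E$ that are homogeneous of degree one. These are the functions $f(\ell) = \min_{p \in K_0} p \cdot \ell$ with $K_0 \subset \R^E$ compact. Convergence in $\sC(E)$ will mean locally uniform convergence with bounded Lipschitz constants. The rational piecewise linear functions are dense, and $k^{-2} \phi^\Z_{k\ba} \to \phi_\ba$. Put
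\begin{equation*}
K(f) = \{ p \in \R^E : p \cdot \ell \geq f(\ell) \text{ for all } \ell \geq 0 \}, \qquad
Z(f) = \prod_{e \in E} x_e \int_{K(f)} e^{-p \cdot x} \, dp .
\end{equation*}
Suppose $K_0 \subset (-c,c)^E$. Partitioning $K(f)$ according to the set $I$ of coordinates that are less than $c$ gives
\begin{equation*}
Z(f) = \sum_{I \subset E} \ \prod_{e \notin I} e^{-c x_e} \prod_{e \in I} x_e \int_{K(f|_I) \cap [-c,c]^I} e^{-p \cdot x} \, dp ,
\end{equation*}
where $f|_I$ is the restriction to the face $\R_{\geq 0}^I$. Thus $Z(f)$ is entire, and its Taylor coefficients depend continuously on $f$.

Rational piecewise linear functions $f_1, \ldots, f_m$ define equivariant divisors on a toric blowup of $\mathbf A^E$. Their product pushes forward to a homogeneous polynomial $\br{f_1 \cdots f_m}_E$ of degree $m$ in the classes $x_e$ of the coordinate hyperplanes, and a factor $\ell_e$ acts as multiplication by $x_e$. Brion's formulas \cite{Br1,Br2} express $\br{e^{-f}}_E$ and $Z(f)$ as the same sum over the vertices of $K(f)$, so
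\begin{equation} \label{eqn:brion}
\br{e^{-f}}_E = Z(f) .
\end{equation}
By polarization and continuity, the bracket extends to a multilinear function on the vector space $\sC(E) - \sC(E)$, and~\eqref{eqn:brion} holds on all of $\sC(E)$.

For a stable graph $\Gamma$, let $\xi_\Gamma$ be the gluing map. Form $Z_\Gamma^\circ(f)$ from $Z(f)$ by discarding the monomials not divisible by $\prod x_e$, dividing by $\prod x_e$, and substituting
\begin{equation} \label{eqn:subst}
x_e = -\psi_h - \psi_{h'},
\end{equation}
where $h$ and $h'$ are the halves of $e$.

\begin{proposition} \label{prop:graphsum}
For $t_1, \ldots, t_r \geq 0$, the class $\br{\exp \sum t_j \theta_{\ba_j}}$ is
\begin{equation} \label{eqn:graphsum}
\exp \Bigl( \frac12 \sum_{i,j} t_j a_{ji}^2 \psi_i \Bigr) \sum_\Gamma \frac{1}{|\Aut \Gamma|} \, \xi_{\Gamma \ast} Z_\Gamma^\circ \Bigl( \sum_j t_j \phi_{\ba_j} \Bigr) .
\end{equation}
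The pullback of $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}$ to the open stratum $\prod_v M_{g(v), n(v)}$ is obtained from $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}_E$ by the substitution~\eqref{eqn:subst}.
\end{proposition}
\begin{proof}
The blowups defined by the $\phi^\Z_{k\ba_j}$ are pulled back along the smooth map from $\oM$ to its Artin fan. A Chow class on the Artin fan is a compatible family of polynomials, one for each stable graph, and pushforwards are computed on each chart separately \cite{MR,PRSS}. The class of such a family on $\oM$ is the graph sum formed as above, and its restriction to an open stratum is given by~\eqref{eqn:subst} \cite{HMPPS}. This proves both statements for the functions $k^{-2} \phi^\Z_{k\ba_j}$. Let $k$ tend to infinity.
\end{proof}

\subsection{The Legendre transform}

Fix $o \in E$ and put $E' = E \smallsetminus \{o\}$. Integrals in $\ell$ and Hessians will be taken on the slice $\ell_o = 1$. The body $K(f)$ is the epigraph of the convex function
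\begin{equation*}
h_f(q) = \sup_{\ell_o = 1} \Bigl( f(\ell) - \sum_{e \in E'} q_e \ell_e \Bigr)
\end{equation*}
on $K(f|_{E'})$. For almost every $q$ in this domain, the supremum is attained at a unique point $\ell(q)$. Integrating out $p_o$, we find
\begin{equation} \label{eqn:legendre}
Z(f) = \prod_{e \in E'} x_e \int_{K(f|_{E'})} e^{-h_f(q) x_o - q \cdot x} \, dq .
\end{equation}

\begin{lemma} \label{lem:MA}
Let $m = |E| - 1$ and $f, f', f'' \in \sC(E)$. Suppose that $f$ is smooth on the open orthant and that $f_0 = f' - f''$ vanishes on its boundary. Then
\begin{equation*}
\br{f_0 f^m}_E = m! \prod_{e \in E} x_e \int f_0 \det (\Hess f) \, d\ell .
\end{equation*}
\end{lemma}
\begin{proof}
For $0 < s < 1$ the functions $h_{f + sf'}$ and $h_{f + sf''}$ have the same domain. Since $f_0$ is Lipschitz and vanishes for $\ell_o = 0$, it is bounded on the slice, and so the two functions differ by $O(s)$. They agree when some $q_e$ exceeds the Lipschitz constants, for then the suprema may be taken over $\ell_e = 0$. By the envelope theorem, their difference divided by $s$ tends to $f_0(\ell(q))$ almost everywhere. Dominated convergence in~\eqref{eqn:legendre} gives
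\begin{equation*}
\br{f_0 e^{-f}}_E = \prod_{e \in E} x_e \int f_0(\ell(q)) \, e^{-h_f(q) x_o - q \cdot x} \, dq .
\end{equation*}
Take the terms of degree $m + 1$ and substitute $q = \nabla f(\ell)$.
\end{proof}

For a source $A = (\ba_1, \ldots, \ba_r)$ with values in $\R^r$, write $\phi_A = \sum \phi_{\ba_j}$ and $Z_\Gamma(A) = Z(\phi_A)$. The body $K(\phi_A)$ consists of those $p$ for which there is an $\R^r$-valued flow $w$ with source $A$ and $p_e \geq \frac12 |w_e|^2$ for all $e$. For $\ell > 0$ the minimizing, or \emph{harmonic}, flow is given by Kirchhoff's formula
\begin{equation} \label{eqn:kirchhoff}
w(\ell) = \sum_T m_T \, w^T, \qquad m_T = \Psi^{-1} \prod_{e \notin T} \ell_e ,
\end{equation}
where $w^T$ is the unique flow with source $A$ supported on the maximal forest $T$. We regard a subset $I \subset E$ as a graph on the vertices of $\Gamma$.

\begin{lemma} \label{lem:recursion}
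For $I \subset E'$, let $w(\ell)$ be the harmonic flow on $\Gamma / I$ and put $p_e = \frac12 |w_e(\ell)|^2$ for $e \notin I$. Then
\begin{equation*}
Z_\Gamma(A) = \sum_{I \subset E'} \ \prod_{e \in E' \smallsetminus I} x_e \int e^{-\sum_{e \notin I} p_e x_e} \, Z_I\bigl(A - \partial w(\ell)\bigr) \det \Bigl( -\frac{\partial p_e}{\partial \ell_{e'}} \Bigr) d\ell ,
\end{equation*}
where the integral and the determinant are over the variables indexed by $E' \smallsetminus I$. The integrals converge absolutely, coefficient by coefficient.
\end{lemma}
\begin{proof}
Suppose $\ell$ vanishes exactly on $I$. The points of $K(\phi_A)$ that minimize $p \cdot \ell$ have the stated coordinates $p_e$ for $e \notin I$. Their remaining coordinates fill the body $K(\phi_{A - \partial w(\ell)})$ of the graph $I$. Partition the domain of~\eqref{eqn:legendre} according to the zero set of $\ell(q)$, and apply the area formula and Fubini's theorem. The determinant is nonnegative because $p = \nabla \phi_A$ and $\phi_A$ is concave. Its integral is the volume of the image of this gradient, which is finite, and the other factors are bounded.
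\end{proof}

\subsection{Subdividing an edge}

Form $\widetilde E$ by replacing $e \in E$ with two elements, of lengths $a$ and $b$, and pull functions back from $E$ by $\ell_e = a + b$. For $f$ on $\R_{\geq 0}^{\widetilde E}$, let $\dot f$ be the derivative in $a$ with $\ell_e$ fixed, and let $f_-$ and $f_+$ be the restrictions to $a = 0$ and $b = 0$. Define
\begin{equation*}
f \star f' = \int_0^{\ell_e} \dot f \dot f' \, da .
\end{equation*}
If $f \in \sC(\widetilde E)$ and $|\dot f| \leq c$, then
\begin{equation*}
f_s = \max_{0 \leq a \leq \ell_e} (f - sa) = f_- + \int_0^{\ell_e} \max(\dot f - s, 0) \, da
\end{equation*}
belongs to $\sC(E)$, and integration in $s$ gives
\begin{equation} \label{eqn:star}
\int_{-c}^c f_s \, ds = \frac12 f \star f + c (f_- + f_+) + \frac12 c^2 \ell_e .
\end{equation}
In particular $\star$ carries differences of concave functions to differences of concave functions.

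\begin{lemma} \label{lem:subdivide}
Let $f, f' \in \sC(\widetilde E) - \sC(\widetilde E)$ satisfy $f_- = f'_+ = 0$, and let $\gamma$ be a formal product of elements of $\sC(E) - \sC(E)$. With $x_e = x_a + x_b$, we have
\begin{equation*}
x_e \br{f f' \gamma}_{\widetilde E} = -x_a x_b \br{(f \star f') \gamma}_E .
\end{equation*}
\end{lemma}
\begin{proof}
First take any $f \in \sC(\widetilde E)$ and $F \in \sC(E)$. The slice $p_a - p_b = ts$ of $K(F + tf)$ is $K(F + tf_s)$, with $p_b$ as the coordinate indexed by $e$. We have $f_s = f_-$ for $s \geq c$ and $f_s = f_+ - s\ell_e$ for $s \leq -c$. Therefore
\begin{multline*}
x_e Z(F + tf) = x_b e^{-tcx_a} Z(F + tf_-) + x_a e^{-tcx_b} Z(F + tf_+) \\
+ t \, x_a x_b \int_{-c}^c e^{-tsx_a} Z(F + tf_s) \, ds .
\end{multline*}
Comparing the coefficients of $t^2$ and using~\eqref{eqn:star}, we obtain
\begin{equation*}
x_e \br{f^2 e^{-F}}_{\widetilde E} = x_b \br{f_-^2 e^{-F}}_E + x_a \br{f_+^2 e^{-F}}_E - x_a x_b \br{(f \star f) e^{-F}}_E .
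\end{equation*}
Now polarize in $f$ and in $F$.
\end{proof}

\section{Feynman periods}

Let $\sT \subset \R$ be the $\Q$-span of the coefficients of the polynomials $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}_E$, over all connected graphs and all integral sources. It is a ring, because $Z_\Gamma$ is multiplicative when two graphs are joined at a vertex. We will prove that $\sT = \sF$ and then evaluate one coefficient.

\subsection{Convergent integrals}

Let $\Gamma$ have at least two edges and first Betti number $h \geq 1$. For $\nu \in \Z^E$ with $\sum \nu_e = kh$, put
\begin{equation*}
G(\nu) = \int \frac{\ell^\nu}{\Psi^k} \prod_{e \in E'} \frac{d\ell_e}{\ell_e} .
\end{equation*}
Let $\nu_T$ be the indicator vector of $E \smallsetminus T$. Since $\Psi$ is comparable to its largest monomial, $G(\nu)$ converges exactly when $\nu$ is interior to the cone $\Pi \subset \R^E$ spanned by the $\nu_T$. This cone has interior points only if $\Gamma$ is $2$-connected, meaning that any two edges lie on a common cycle. On a unit cube in logarithmic coordinates, the integral of $|N|$ is comparable to the largest monomial of $N$, by the equivalence of norms in finite dimension. So in an absolutely convergent integral~\eqref{eqn:period} each monomial converges separately, and the Feynman periods of $\Gamma$ are the rational combinations of the convergent $G(\nu)$.

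\begin{lemma} \label{lem:small}
If $\Gamma$ has $h \leq 2$, or has at most six edges and is not the complete graph $K_4$, then its Feynman periods are rational.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is $2$-connected with at least two edges. A simple graph with all valences at least three has $h \geq 3$ and at least six edges, and if it has exactly six it is $K_4$. So $\Gamma$ has two edges in series or in parallel. Write their lengths as $s\ell$ and $(1-s)\ell$ in the first case, and as $\ell / s$ and $\ell / (1-s)$ in the second. Then $G(\nu)$ factors as a beta integral with integer exponents times a period of the graph in which the two edges are replaced by one. We conclude by induction.
\end{proof}

\begin{proposition} \label{prop:upper}
The Taylor coefficients of $Z_\Gamma(A)$ are polynomials in $A$ with coefficients in $\sF$. For the graphs of Lemma~\ref{lem:small} these polynomials are rational.
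\end{proposition}
\begin{proof}
They are polynomials by~\eqref{eqn:brion}, so it is enough to treat rational $A$. Use Lemma~\ref{lem:recursion} and induction on the number of edges. By~\eqref{eqn:kirchhoff}, each term is a sum of Feynman periods of $\Gamma / I$ multiplied by coefficients of $Z_I$. The hypothesis of Lemma~\ref{lem:small} passes to $I$ and to $\Gamma / I$.
\end{proof}

\subsection{Walks}

Let $Q$ be a matrix whose rows form a basis of $H_1(\Gamma, \Z) \subset \Z^E$. Put $L = \operatorname{diag}(\ell_e)$, so that $\Psi = \det (Q L Q^t)$, and let $M = Q^t (Q L Q^t)^{-1} Q$. To any sequence of edges $e_0, \ldots, e_k$ we attach the function
\begin{equation*}
[e_0 \cdots e_k] = \ell_{e_0} M_{e_0 e_1} \ell_{e_1} \cdots M_{e_{k-1} e_k} \ell_{e_k} ,
\end{equation*}
which we call a \emph{walk of length $k$}. It is homogeneous of degree one. Let $\sD(\Gamma)$ be the space of differences of those functions in $\sC(E)$ that are given on the open orthant by elements of $\Q[\ell, \Psi^{-1}]$.

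\begin{lemma} \label{lem:walks}
Every walk on a connected graph belongs to $\sD(\Gamma)$. If $f_1, \ldots, f_m$ are walks, the coefficients of $\br{f_1 \cdots f_m}_E$ belong to $\sT$.
\end{lemma}
\begin{proof}
We have $2\phi_{\partial w} = w^t (L - LML) w$. So walks of length at most one are rational combinations of energies and linear functions, and both claims hold for them.

Let $k \geq 2$ and subdivide the edge $e = e_1$. This does not change $QLQ^t$, and it duplicates a row and a column of $M$. In particular a walk pulls back to a sum of walks of the same length. The functions
\begin{equation*}
f = \ell_{e_0} M_{e_0 e} \, a, \qquad f' = b \, M_{e e_2} \ell_{e_2} \cdots M_{e_{k-1} e_k} \ell_{e_k}
\end{equation*}
are sums of walks of lengths $1$ and $k - 1$ on the subdivided graph. They satisfy $f_- = f'_+ = 0$ and $f \star f' = -[e_0 \cdots e_k]$. Since $\Psi$ depends only on $a + b$, restriction and the operation $\star$ take values in $\Q[\ell, \Psi^{-1}]$. The first claim now follows from~\eqref{eqn:star} by induction on $k$. The second follows from Lemma~\ref{lem:subdivide} by induction on $\sum \max(k_i - 1, 0)$, where $k_i$ is the length of $f_i$.
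\end{proof}

\begin{proposition} \label{prop:all}
$\sT = \sF$.
\end{proposition}
\begin{proof}
Proposition~\ref{prop:upper} gives $\sT \subset \sF$. Let $\Gamma$ be $2$-connected; we must show that every convergent $G(\nu)$ lies in $\sT$.

Let $\sR$ be the $\Q$-algebra generated by the functions $m_T$ of~\eqref{eqn:kirchhoff}, and put $u = \prod_T m_T$. As $\Gamma$ is $2$-connected, the $\nu_T$ generate the lattice of vectors whose sum is divisible by $h$. Hence $\sR[u^{-1}]$ is the coordinate ring of the variety
\begin{equation*}
X = \Bigl\{ \ell_o = 1, \ \Psi \prod \ell_e \neq 0 \Bigr\} .
\end{equation*}
Let $\sM$ be the $\Q$-span of the walks that visit every edge. Each $m_T$ is the principal minor of $LM$ indexed by $E \smallsetminus T$, as in the transfer current theorem \cite{BP}. It is therefore a polynomial in cyclic products $\ell_{e_1} M_{e_1 e_2} \cdots \ell_{e_j} M_{e_j e_1}$. A cyclic product can be spliced into any walk that visits $e_1$, so $\sM$ is an $\sR$-module.

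Elements of $\sM$ vanish at a general point of each facet of the orthant, and hence on its whole boundary by continuity. Let $\sN \subset \sR[u^{-1}]$ be the $\sR$-module spanned by the functions
\begin{equation*}
f_0 \det (\Hess f) \prod_{e \in E'} \ell_e \qquad (f_0, f \in \sM) .
\end{equation*}
Both sides of Lemma~\ref{lem:MA} are polynomial in $f$, so that lemma holds for all $f \in \sD(\Gamma)$. Together with Lemma~\ref{lem:walks}, it shows that every element of $\sN$ has its integral against $\prod d\ell_e / \ell_e$ in $\sT$.

We claim that $\sN$ has no common zero on $X(\C)$. At any point of $X(\C)$, the image of the symmetric matrix $M$ is $H_1(\Gamma, \C)$. Since $\Gamma$ is $2$-connected, this subspace does not split along a partition of $E$, and so $M$ is not block diagonal. It follows that some walk through all the edges is nonzero at the point. As $\sR \otimes \C$ surjects onto the $2$-jets there, so does $\sM \otimes \C$. We can thus make both $f_0$ and $\det \Hess f$ nonzero, which proves the claim. By the Nullstellensatz, $u^j \sR \subset \sN$ for some $j$.

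The semigroup generated by the $\nu_T$ contains all lattice points of some translate of $\Pi$. Hence $\ell^\nu \Psi^{-k} \in u^j \sR$, and $G(\nu) \in \sT$, as soon as $\lambda(\nu)$ is large for each of the integral linear forms $\lambda \geq 0$ defining the facets of $\Pi$. We reduce to this case by the integration by parts used in \cite{NP}. If $G(\nu)$ converges then $\lambda(\nu) > 0$, and invariance of the measure under $\sum \lambda_e \ell_e \, \partial / \partial \ell_e$ gives
\begin{equation*}
\lambda(\nu) \, G(\nu) = k \sum_T \lambda(\nu_T) \, G(\nu + \nu_T) .
\end{equation*}
In every nonzero term on the right, the value of $\lambda$ has increased and the values of the other facet forms have not decreased. Finitely many such steps complete the proof.
\end{proof}

\subsection{The tetrahedron} \label{sec:K4}

Let $\Gamma = K_4$, with sources $\ba = (1,-1,0,0)$ and $\bb = (0,0,1,-1)$.

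\begin{proposition} \label{prop:K4}
The coefficient of $t_1^3 t_2^3 \prod x_e$ in $Z(t_1 \phi_\ba + t_2 \phi_\bb)$ is congruent modulo $\Q$ to $\pm \frac{2}{121275} \zeta(3)$.
\end{proposition}

\begin{proof}
The $\R^2$-valued flows with source $(\ba, \bb)$ form an affine space of dimension six. Let $\Sigma$ be the five-dimensional open simplex of positive edge lengths up to scale, mapped to this space by the harmonic flow. Put $p_e = \frac12 |w_e|^2$ and $\Omega = \bigwedge_e dp_e$.

\emph{Step 1: reduction to a primitive of $\Omega$.} If $\eta$ is a polynomial $4$-form with rational coefficients, then $\int_\Sigma d\eta \in \Q$. To see this, compactify $\Sigma$ by blowing up all faces of the simplex. The $m_T$ extend smoothly. The facets are indexed by proper nonempty subsets $I \subset E$, and on a facet each $m_T$ restricts either to zero or to a product of the corresponding functions for $I$ and $\Gamma / I$, by the factorization of $\Psi$ \cite{BEK}. Stokes' theorem then gives products of Feynman periods of graphs with at most five edges, and Lemma~\ref{lem:small} applies.

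Now let $t_1, t_2$ be squares of rational numbers and apply Lemma~\ref{lem:recursion} to the source $(\sqrt{t_1} \ba, \sqrt{t_2} \bb)$. The terms with $I \neq \varnothing$ are rational. The term with $I = \varnothing$ contributes $\pm \int_\Sigma p'_o \bigwedge_{e \neq o} dp'_e$ to the coefficient of $\prod x_e$, where $p'_e = \frac12 (t_1 w_{e,1}^2 + t_2 w_{e,2}^2)$. The differential of this integrand is $\pm t_1^3 t_2^3 \Omega$. So the number we want is congruent to $\pm \int_\Sigma \omega$ for \emph{any} polynomial form $\omega$ over $\Q$ with $d\omega = \Omega$.

\emph{Step 2: coordinates.} Let $\be_1, \be_2$ be the standard basis of $\R^2$. A flow is given by three vectors $u_1, u_2, z \in \R^2$. The edges $12$ and $34$ carry $\be_1 - u_1$ and $\be_2 - u_2$, and the other four edges, indexed by signs $\epsilon_1, \epsilon_2$, carry $\frac12 (z + \epsilon_1 u_1 + \epsilon_2 u_2)$. Introduce birational coordinates $\xi_i, \mu_i, y_i$ by
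\begin{gather*}
z = y_1 u_1 + y_2 u_2, \qquad c_i = \xi_i / (1 - \xi_i), \\
\be_1 - u_1 = c_1 (u_1 + \mu_1 u_2), \qquad \be_2 - u_2 = c_2 (u_2 + \mu_2 u_1) .
\end{gather*}
Put $R_i = 1 - y_i^2$, and note that
\begin{equation*}
\Delta := \det(u_1, u_2) = \frac{(1 - \xi_1)(1 - \xi_2)}{1 - \xi_1 \xi_2 \mu_1 \mu_2} .
\end{equation*}
Scale the lengths of the four signed edges to have sum $4$. They can then be written uniquely as
\begin{equation} \label{eqn:lengths}
(1 - \epsilon_1 y_1)(1 - \epsilon_2 y_2) + \epsilon_1 \epsilon_2 \rho
\end{equation}
for some real numbers $y_1, y_2, \rho$, and twice the energy on these edges is
\begin{equation*}
|z - y_1 u_1 - y_2 u_2|^2 + R_1 |u_1|^2 + R_2 |u_2|^2 + 2\rho \, u_1 \cdot u_2 .
\end{equation*}
For the harmonic flow, the two meanings of $y_i$ therefore agree, and $c_1 = R_1 / \ell_{12}$, $c_2 = R_2 / \ell_{34}$, $\mu_i = \rho / R_i$. Thus $\Sigma$ is parameterized by $\xi \in (0,1)^2$ and by those $(y_1, y_2, \rho)$ that make the four numbers~\eqref{eqn:lengths} positive.

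\emph{Step 3: the primitive.} On the signed edges,
\begin{equation*}
4p_e = N + \epsilon_1 \, z \cdot u_1 + \epsilon_2 \, z \cdot u_2 + \epsilon_1 \epsilon_2 \, u_1 \cdot u_2, \qquad N = \tfrac12 (|z|^2 + |u_1|^2 + |u_2|^2) .
\end{equation*}
Modulo the differentials of $z \cdot u_1$, $z \cdot u_2$, and $u_1 \cdot u_2$, we have $dN \equiv R_1 u_1 \cdot du_1 + R_2 u_2 \cdot du_2$. So $\pm 16 \Omega$ is the product of $d(z \cdot u_1) \, d(z \cdot u_2)$ with the four forms
\begin{gather*}
c_1 (u_1 + \mu_1 u_2) \cdot du_1, \qquad c_2 (u_2 + \mu_2 u_1) \cdot du_2, \\
u_2 \cdot du_1 + u_1 \cdot du_2, \qquad R_1 u_1 \cdot du_1 + R_2 u_2 \cdot du_2 .
\end{gather*}
This product is $\pm c_1 c_2 (\mu_1 R_1 - \mu_2 R_2) \Delta^3 \, d^4u \, d^2z$. Up to sign, $d^4u = \Delta^4 c_1 c_2 \, d^2c \, d^2\mu$, and $d^2z \equiv \Delta \, d^2y$ modulo $du$. Hence
\begin{equation*}
\Omega = \pm \frac{W}{16} (\mu_1 R_1 - \mu_2 R_2) \, d^2\xi \, d^2\mu \, d^2y, \qquad
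W = \frac{\xi_1^2 \xi_2^2 (1 - \xi_1)^4 (1 - \xi_2)^4}{(1 - \xi_1 \xi_2 \mu_1 \mu_2)^8} .
\end{equation*}
In particular $\Omega = (J_0 + J_2) \, d^4u \, d^2z$, where $J_i$ is a polynomial that is homogeneous of degree $i$ in $z$. We take
\begin{equation*}
\omega = \bigl( \tfrac12 J_0 + \tfrac14 J_2 \bigr) \, d^4u \, (z_1 \, dz_2 - z_2 \, dz_1) .
\end{equation*}
On $\Sigma$ we have $J_2 = -J_0$ and $\mu_i = \rho / R_i$, so that there
\begin{equation*}
\omega = \pm \frac{W}{64} (\mu_1 - \mu_2) \, d^2\xi \, d^2\mu \, (y_1 \, dy_2 - y_2 \, dy_1)
= \pm \frac{W}{32} \, \frac{\rho^2 (R_1 - R_2)^2}{R_1^3 R_2^3} \, d^2\xi \, d\rho \, d^2y .
\end{equation*}

\emph{Step 4: integration.} Changes of sign of the $y_i$ divide $\Sigma$ into four pieces with equal integrals. One of them is $-1 < y_1 < y_2 < 1$, $0 < \rho < (1 + y_1)(1 - y_2)$. On it we use the variables
\begin{equation*}
s = \frac{\rho}{\sqrt{R_1 R_2}}, \qquad \tau = \frac{(1 + y_1)(1 - y_2)}{\sqrt{R_1 R_2}}, \qquad v = \sqrt{R_1 / R_2},
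\end{equation*}
which range over $0 < s < \tau < v < 1/\tau$. We have
\begin{equation*}
\mu_1 \mu_2 = s^2, \qquad \frac{(R_1 - R_2)^2}{R_1 R_2} = (v - v^{-1})^2, \qquad \frac{d^2y}{\sqrt{R_1 R_2}} = \frac{2 \, d\tau \, dv}{(1 - \tau^2) v} .
\end{equation*}
Expanding $W$ in a binomial series gives
\begin{equation*}
s^2 \int W \, d^2\xi = \frac{4}{35} \sum_{k \geq 1} \frac{k(k+1)}{(k+2) \cdots (k+6)} \, s^{2k} .
\end{equation*}
Put $B(k) = k(k+1) / \bigl( (2k+1)(k+2) \cdots (k+6) \bigr)$ and $T_k = \sum_{m > k} m^{-2}$. Integrating over $s$ and $v$, we find
\begin{align*}
\pm \int_\Sigma \omega &= \frac{1}{35} \sum_{k \geq 1} B(k) \int_0^1 \tau^{2k+1} \, \frac{\tau^{-2} - \tau^2 + 4 \log \tau}{1 - \tau^2} \, d\tau \\
&= \frac{1}{70} \sum_{k \geq 1} \frac{1}{(k+2) \cdots (k+6)} - \frac{1}{35} \sum_{k \geq 0} B(k) T_k .
\end{align*}
The first sum telescopes to a rational number. For the second, write
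\begin{equation*}
B(k) = \frac{b}{2k+1} + \sum_{i=2}^6 \frac{b_i}{k+i}, \qquad b = -\frac{8}{10395}, \qquad \sum b_i = -\frac b2 .
\end{equation*}
Let $H_m$ be the harmonic numbers. The classical Euler sums $\sum H_m / m^2 = 2\zeta(3)$ and $\sum H_{2m} / m^2 = \frac{11}{4} \zeta(3)$ give
\begin{align*}
\sum_{k \geq 0} \frac{T_k}{2k+1} &= \sum_{m \geq 1} \frac{H_{2m} - \frac12 H_m}{m^2} = \frac74 \zeta(3), \\
\sum_{k \geq 0} \frac{T_k}{k+i} &= \sum_{m \geq 1} \frac{H_{m+i-1} - H_{i-1}}{m^2} = 2\zeta(3) - \sum_{j=1}^{i-1} \frac{H_j}{j^2} .
\end{align*}
So $\pm \int_\Sigma \omega$ is congruent modulo $\Q$ to $-\frac{1}{35} \cdot \frac34 b \, \zeta(3) = \frac{2}{121275} \zeta(3)$.
\end{proof}

\section{Proof of the main theorem}

Part~(i) is the combination of Propositions~\ref{prop:asymptotic} and~\ref{prop:graphsum}, with
\begin{equation*}
P_{g,n}^r = (g!)^{-r} \br{\theta_{\ba_1}^g \cdots \theta_{\ba_r}^g} .
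\end{equation*}
For the other two parts we must check that the periods in the graph sum are not lost to relations in the cohomology of $\oM$.

\subsection{Rationality}

If $g \leq 2$ then every stable graph has first Betti number at most two, and $P_{g,n}^r$ is rational by Proposition~\ref{prop:upper}. If $r = 1$ then $\DR_g$ is a polynomial with rational coefficients \cite{Pi,Sp}, and $P_{g,n}^1$ is its part of degree $2g$.

Next take $g = 3$, $n = 4$, and the weightings $\ba$, $\bb$ of Section~\ref{sec:K4}. Only graphs with at most six edges contribute to $P_{3,4}^2(\ba, \bb)$, and all contributions are rational except possibly those of stable graphs whose underlying graph is $K_4$. These differ by the positions of the four legs. Exactly one of them, $\Gamma_0$, has a leg at each vertex, and it has no automorphisms.

Let $\varpi_j$ be the pullback of the $\psi$ class of $\oM_{3,1}$ by the map that remembers the $j$-th marking. Let $\Delta_{ij}$ be the pullback of the diagonal divisor of $\oM_{3,2}$ by the map that remembers the markings $i$ and $j$. Define
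\begin{equation*}
\alpha = \prod_{j=1}^4 \Bigl( \varpi_j - \sum_{i < j} \Delta_{ij} \Bigr) .
\end{equation*}
On the stratum of a $K_4$ graph, $\Delta_{ij}$ vanishes unless $i$ and $j$ are on the same vertex. So $\alpha$ has degree one on the stratum $(\oM_{0,4})^4$ of $\Gamma_0$. Suppose instead that some vertex has several legs, the first two being $i < j$. Then $\alpha$ has the factor $\varpi_i (\varpi_j - \Delta_{ij})$. This is pulled back from $\oM_{0,5}$, where it has degree $1 - 1 = 0$, and so $\alpha$ vanishes on the stratum. Proposition~\ref{prop:K4} now gives~\eqref{eqn:zeta}, with $|q'| = 2/121275$. By \cite{Ap}, the class $\br{\theta_\ba^3 \theta_\bb^3}$ on $\oM_{3,4}$ is not rational.

Finally let $g \geq 3$ and $r \geq 2$, and suppose $P_{g,n}^r$ were rational for all $n$. By Corollary~\ref{cor:lower}, $\br{\theta_\ba^3 \theta_\bb^3}$ would be rational on $\oM_{g,4}$. We have just excluded this for $g = 3$. For $g > 3$, pull back to $\oM_{3,5}$ by attaching a fixed smooth curve of genus $g - 3$ at the fifth marking. The energies do not depend on the length of the new edge, so by Proposition~\ref{prop:graphsum} we obtain the class $\br{\theta_\ba^3 \theta_\bb^3}$ of $\oM_{3,5}$. Multiplying by $\psi_5$ and forgetting the fifth marking gives eight times the class on $\oM_{3,4}$. This contradiction proves~(ii).

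\subsection{The span of the limits}

Let $W \subset \R$ be the span of the limits in~(iii). By~(i), it is the smallest $\Q$-subspace such that all the classes $P_{g,n}^r(\ba_1, \ldots, \ba_r)$ lie in $H^\ast(\oM_{g,n}, \Q) \otimes W$. Propositions~\ref{prop:graphsum} and~\ref{prop:upper} show that $W \subset \sF$.

Conversely, Corollary~\ref{cor:lower} shows that every $\br{\theta_{\ba_1} \cdots \theta_{\ba_r}}$ has coefficients in $W$. Since $\theta_\ba + \phi_\ba$ is a rational combination of $\psi$ classes, the same is true of every $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}$. Let $\Gamma$ be a connected graph with integral sources $\ba_1, \ldots, \ba_r$. Make it a stable graph by giving each vertex one leg and a genus that is large compared with $r$, so that the sources become weightings. By Proposition~\ref{prop:graphsum}, the restriction of $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}$ to $\prod_v M_{g(v), n(v)}$ is the polynomial $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}_E$ evaluated at $x_e = -\psi_h - \psi_{h'}$.

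In any fixed degree and for large genus, the cohomology of $M_{g,n}$ is a polynomial ring in $\psi_1, \ldots, \psi_n$ over that of $M_g$ \cite{Lo}. The monomials of degree $r$ in the $x_e$ are therefore linearly independent rational classes on the stratum, and all coefficients of $\br{\phi_{\ba_1} \cdots \phi_{\ba_r}}_E$ belong to $W$. Thus $\sT \subset W$, and Proposition~\ref{prop:all} gives $W = \sF$. \qed

\end{document}
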